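\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Homogenization of quasiperiodic hyperbolic equations:\\ operator error estimates for all times\\ and absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A_\eps=-\operatorname{div}g(x/\eps)\nabla$ act in $L_2(\R^d)$, where $g$ is analytic, quasiperiodic and positive definite. The dimension and the contrast are arbitrary. For almost every choice of the frequencies, we approximate $\cos(tA_\eps^{1/2})$ and $A_\eps^{-1/2}\sin(tA_\eps^{1/2})$ in operator norms by the same functions of a translation invariant operator. The error is at most $C\eps$, with $C$ independent of $t\in\R$. We also prove that, for almost every phase, the spectrum of $A_1$ near zero is purely absolutely continuous and all waves in this part of the spectrum propagate ballistically. Both results come from a construction of exact quasiperiodic Bloch waves.
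\end{abstract}

\section*{Introduction}

This paper concerns operator error estimates in homogenization of the wave equation. For periodic media they were developed in \cite{BSu08,DSu,M}, and their right-hand sides grow with time. In a periodic medium, Floquet theory explains this growth by dispersion and shows how to remove it. We treat quasiperiodic media, where Floquet theory is not available, and obtain estimates on the whole time axis.

\subsection{Problem setting}
Let $G$ be a real-analytic function on the torus $\T^N$ whose values are positive definite real symmetric $(d\times d)$-matrices. Given frequencies $\omega_1,\dots,\omega_N\in\R^d$ and a phase $\vartheta\in\T^N$, put
\begin{equation}\label{g}
g(x)=G\bigl(\vartheta_1+\langle\omega_1,x\rangle,\dots,\vartheta_N+\langle\omega_N,x\rangle\bigr),\qquad
A_\eps=-\operatorname{div}g(x/\eps)\nabla,\qquad A=A_1 .
\end{equation}
A superposition of two periodic media with incommensurate lattices is an example. The solution of $\partial_t^2u_\eps=-A_\eps u_\eps$ with Cauchy data $(\phi_0,\phi_1)$ is
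\[
u_\eps(t)=\cos(tA_\eps^{1/2})\phi_0+A_\eps^{-1/2}\sin(tA_\eps^{1/2})\phi_1 .
\]
We ask for how long $A_\eps$ can be replaced here by a translation invariant operator. We also ask whether the medium can trap long waves.

\subsection{Main results}
For almost all frequencies we construct a function $\lambda(k)=\langle g^0k,k\rangle+o(|k|^2)$, where $g^0$ is the usual effective matrix. The operator $A^0_\eps=\eps^{-2}\lambda(\eps D)$ satisfies
\begin{align}
\sup_{t\in\R}\bigl\|\cos(tA_\eps^{1/2})-\cos(t(A^0_\eps)^{1/2})\bigr\|_{H^2\cap L_1\to L_2}&\le C\eps,\label{cos}\\
\sup_{t\in\R}\bigl\|A_\eps^{-1/2}\sin(tA_\eps^{1/2})-(A_\eps^0)^{-1/2}\sin(t(A^0_\eps)^{1/2})\bigr\|_{H^1\cap L_1\to L_2}&\le C\eps\label{sin}
\end{align}
for every phase. Moreover, there is $E_0>0$ such that, for almost every phase, the spectrum of $A$ in $[0,E_0]$ is \emph{purely absolutely continuous}, and every wave in this spectral range travels with nonzero asymptotic speed. We do not assume that $g$ is close to a constant or to a periodic matrix.

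\subsection{Survey}
For periodic coefficients, Birman and Suslina \cite{BSu08} compared the cosine function with that of $-\operatorname{div}g^0\nabla$ in the $(H^2\to L_2)$-norm, with error $C\eps(1+|t|)$. Dorodnyi and Suslina \cite{DSu} studied the sharpness of such bounds. Our starting point is the paper of Meshkova \cite{M}. There the $(H^2\to L_2)$-estimate for the cosine and the $(H^1\to L_2)$-estimate for the sine are deduced from elliptic results by a Trotter--Kato argument with a corrector.

Quantitative elliptic homogenization in quasiperiodic media goes back to Kozlov \cite{Ko}. For waves, Benoit and Gloria \cite{BG} introduced approximate Bloch waves. In smooth Diophantine media these reach times $\eps^{-m}$ for every $m$; see also \cite{DGR}. Stretched exponential time scales for weak quasiperiodic potentials were reached in \cite{DGS}. Duerinckx and Gloria \cite{DG} used long-time homogenization to bound from below the localization length of possible low-energy eigenfunctions of $A$. These methods stop at a finite time and do not determine the spectral type.

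In dimension one, Bloch waves and absolutely continuous spectrum are provided by KAM theory \cite{DiSi,El}. In higher dimensions, the closest results concern $-\Delta+V$. Karpeshina and Shterenberg \cite{KS} and Karpeshina, Parnovski and Shterenberg \cite{KPS} constructed an absolutely continuous component at high energies. Shi \cite{Sh} proved absence of eigenvalues for small analytic potentials. To our knowledge, for $d\ge2$ neither homogenization for all times nor absolute continuity of the lower spectrum of \eqref{g} was known.

\subsection{Method}
In \cite{M}, the corrector intertwines the original and the effective resolvents approximately. Integrating the defect in time produces the factor $|t|$. We build an exact intertwining operator from eigenvectors of the fibre operators $H(k)$, which act in $\ell_2(\Z^N)$. This passage to the dual lattice is a form of Aubry duality, cf.\ \cite{GJLS}.

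After a normalization, $H(k)-E$ is bounded. For small $E$ it is also coercive away from a sparse set of sites, whatever the contrast. This allows us to use Bourgain's multiscale scheme for quasiperiodic localization \cite{Bo1,Bo2}; see also \cite{BGS,JLS}. The following ideas are taken from that theory: elimination of frequencies by semialgebraic geometry, regular annuli, the use of Cartan's estimate, and the removal of double resonances \cite{BoG}. The lemmas of Section~\ref{s3} are versions of Bourgain's lemmas, with proofs adapted to our setting.

We work with single columns of an approximate inverse instead of Green's functions of boxes, which avoids boundary effects. Two more ingredients are needed. Convexity of the lowest eigenvalue of a finite section, obtained by a threshold argument as in \cite{BSu}, makes the exceptional set of quasimomenta small to every order. Finally, we show that the group velocity is nonzero almost everywhere on every low-energy branch. This turns localization for $H(k)$ into pure absolute continuity for $A$.

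\subsection{Plan of the paper}
Section~\ref{s1} collects definitions and known facts. Section~\ref{s2} states the theorems and derives the error estimates from the existence of Bloch waves. Sections~\ref{s3} and~\ref{s4} contain the multiscale analysis. Bloch waves are constructed in Section~\ref{s5}, and the spectral theorem is proved in Section~\ref{s6}. Section~\ref{s7} treats solutions of the Cauchy problem.

\subsection{Notation}
We write $D=-i\nabla$, and $\widehat\phi$ is the unitary Fourier transform. The symbol $\|\cdot\|$ is the norm in $L_2$ or $\ell_2$, and $\|\cdot\|_1$ is the norm in $\ell_1$. The norm in $H^s\cap L_1$ is the sum of the two norms. On $\Z^N$ we use the maximum norm, $\Lambda_R=\{n:|n|\le R\}$, and $\delta_n$ is the standard basis. The principal submatrix of a matrix $M$ on a set $\Lambda$ is $M_\Lambda$. Vectors on $\Lambda$ are extended by zero. Cubes are closed and parallel to the axes. Positive constants are denoted by $c$ and $C$.

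\section{Preliminaries. Known results}\label{s1}

\subsection{Coefficients and frequencies}
Let $N>d\ge1$ and $\T^N=(\R/2\pi\Z)^N$, with normalized measure. We assume
\[
\alpha I\le G\le\alpha^{-1}I,\qquad |\widehat G(n)|\le Ce^{-c_0|n|}.
\]
We fix a basis $\omega_1,\dots,\omega_d$ of $\R^d$ and regard $\omega=(\omega_{d+1},\dots,\omega_N)\in\R^{d(N-d)}$ as a parameter. Put $n\omega=\sum_{j=1}^Nn_j\omega_j$ and $\tau=N+1$. For almost every $\omega$ there is $\gamma>0$ such that
\begin{equation}\label{dio}
|n\omega|\ge\gamma|n|^{-\tau},\qquad 0\ne n\in\Z^N .
\end{equation}
It therefore suffices to fix a unit cube $\mathcal O$ and a number $\gamma$, and to work with the set $\mathcal O_\gamma$ of $\omega\in\mathcal O$ satisfying \eqref{dio}.

\subsection{The fibre operators}
For $k\in\R^d$ let $(D_k\psi)(n)=(k+n\omega)\psi(n)$, and let $\mathcal G$ be convolution with $\widehat G$. The closed form $\langle\mathcal GD_k\psi,D_k\psi\rangle$ defines a selfadjoint operator $H(k)\ge\alpha D_k^*D_k$ in $\ell_2(\Z^N)$. Rapidly decreasing sequences belong to its domain. Its matrix is
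\[
H(k)_{nm}=(k+n\omega)^T\widehat G(n-m)(k+m\omega).
\]
Replacing $k$ by $k+n\omega$ shifts the matrix by $n$. The map
\[
(\mathcal Uf)(\vartheta,x)=(2\pi)^{-d/2}\sum_n\int f(k,n)\,e^{i\langle n,\vartheta\rangle+i\langle k+n\omega,x\rangle}\,dk
\]
is unitary from $L_2(\R^d;\ell_2)$ onto $L_2(\T^N\times\R^d)$. Comparison of the forms shows that it takes $\int^\oplus H(k)\,dk$ to $\int^\oplus A\,d\vartheta$. The effective matrix is given by
\begin{equation}\label{g0}
\langle g^0k,k\rangle=\inf_\chi\|\mathcal G^{1/2}(k\delta_0+D_0\chi)\|^2,
\end{equation}
where $\chi$ runs over finitely supported sequences.

Let $\mu_k$ be the spectral measure of $\delta_0$ for $H(k)$. The next lemma is standard.

\begin{lemma}\label{gen}
For $\mu_k$-almost every $E$ there is a sequence $\psi^E$ solving the matrix equation $H(k)\psi^E=E\psi^E$, with
\[
\psi^E(0)=1,\qquad|\psi^E(n)|\le K(E)(1+|n|)^N,\qquad\int K(E)^2d\mu_k\le C.
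\]
At an atom, $\psi^E=1_{\{E\}}(H(k))\delta_0/\mu_k(\{E\})$.
\end{lemma}
\begin{proof}
Let $\psi^E(n)$ be the density of the measure $I\mapsto\langle1_I(H)\delta_0,\delta_n\rangle$ with respect to $\mu_k$. Its norm in $L_2(\mu_k)$ is at most one. Take $K(E)^2=\sum_n(1+|n|)^{-2N}|\psi^E(n)|^2$. The equation follows from $\langle H1_I(H)\delta_0,\delta_n\rangle=\langle1_I(H)\delta_0,H\delta_n\rangle$ for bounded $I$.
\end{proof}

\subsection{Semialgebraic sets}
A set in $\R^m$ has \emph{complexity at most} $B\ge2$ if it is a Boolean combination of inequalities involving at most $B$ polynomials of degree at most $B$. The complexity of a function is that of its graph. The number of variables will always be bounded in terms of $d$ and $N$. The exponents $C$ below do not depend on the coefficients of the polynomials.

\smallskip\noindent(S1) A set defined by a fixed first-order formula from sets of complexity at most $B$ has complexity at most $B^C$. This is quantitative quantifier elimination; see \cite[Chapter 14]{BPR} and \cite[Chapter 9]{Bo1}. Such a set meets every line in at most $B^C$ intervals or points.

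\smallskip\noindent(S2) If a set of complexity at most $B$ has bounded sections, one can select a point in each nonempty section by a function of complexity at most $B^C$. (Choose the coordinates successively as midpoints of first components.) A function $f$ of complexity at most $B$ is differentiable almost everywhere. On every line it has at most $B^C$ pieces of monotonicity, so its variation there is at most $B^C\sup|f|$.

\smallskip\noindent(S3) Let $Y$ have complexity at most $B$ and lie in a cube of side $R\ge\rho$. Then
\[
\mes(Y+[-\rho,\rho]^m)\le\mes Y+B^C\rho R^{m-1}.
\]
If $Y$ contains no cube of side $\rho$, then $\mes Y\le B^C\rho R^{m-1}$. To see this, dilate or erode $Y$ in one coordinate at a time and use (S1).

\subsection{Cartan's estimate}
The next lemma follows by applying Cartan's estimate \cite[Lecture 11]{Le} on the lines through $\theta_1$ and integrating in polar coordinates.

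\begin{lemma}\label{cartan}
Let $\theta_1\in\R^d$. Suppose that $F$ is analytic in the complex ball $|\theta-\theta_1|\le20d\eta$ and satisfies $|F|\le e^{b}|F(\theta_1)|$ there, with $F(\theta_1)\neq 0$. Then for $h\ge1$
\[
\mes\{\theta\in\R^d:\ |\theta-\theta_1|\le d\eta,\ |F(\theta)|<e^{-bh}|F(\theta_1)|\}\le C\eta^de^{-h}.
\]
\end{lemma}

\section{Main results}\label{s2}

\subsection{Bloch waves and the effective operator}
\begin{theorem}\label{bloch}
Let $q>0$. For almost every $\omega$ there are a bounded Borel set $\mathcal K\subset\R^d\setminus\{0\}$ and Borel functions $\lambda(k)$, $\psi_k$ on $\mathcal K$ such that $H(k)\psi_k=\lambda(k)\psi_k$, $\psi_k(0)=1$, and
\begin{gather}
\mes\{k\notin\mathcal K:|k|\le r\}\le Cr^{d+q},\qquad0<r\le1,\label{b1}\\
(1+|k+n\omega|^{-1})\,|\psi_k(n)|\le C|k|e^{-|n|^{1/3}},\qquad n\ne0,\label{b2}\\
\tfrac12\alpha|k|^2\le\lambda(k)\le2\alpha^{-1}|k|^2,\qquad\lambda(k)=\langle g^0k,k\rangle+o(|k|^2)\quad(k\to0).\label{b3}
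\end{gather}
\end{theorem}
The proof is in Subsection~\ref{pb}. We take $q=d+4$, set $\lambda(k)=\langle g^0k,k\rangle$ outside $\mathcal K$, and define
\[
A_\eps^0=\eps^{-2}\lambda(\eps D).
\]

\subsection{Approximation for all times}
\begin{theorem}\label{main}
For almost every $\omega$ there is $C$ such that \eqref{cos} and \eqref{sin} hold for all $\vartheta\in\T^N$ and $0<\eps\le1$. More generally, every bounded Borel function $f$ satisfies
\begin{equation}\label{f}
\|f(A_\eps)-f(A^0_\eps)\|_{H^2\cap L_1\to L_2}\le C\eps\sup|f|.
\end{equation}
\end{theorem}

\subsection{The lower spectrum}
\begin{theorem}\label{ac}
For almost every $\omega$ there is $E_0>0$ such that the following holds for almost every $\vartheta$. The spectrum of $A$ in $[0,E_0]$ is purely absolutely continuous, and every $\phi$ in the range of $1_{[0,E_0]}(A)$ satisfies
\begin{equation}\label{ball}
\lim_{s\to+0}\ \limsup_{|t|\to\infty}\int_{|x|\le s|t|}|e^{-itA^{1/2}}\phi|^2\,dx=0 .
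\end{equation}
\end{theorem}
The proof is in Section~\ref{s6}. The range in question is nontrivial, because $0\le A\le\alpha^{-1}|D|^2$. By scaling, the theorem applies to $A_\eps$ on $[0,E_0\eps^{-2}]$.

\subsection{Proof of Theorem~\ref{main}}
Suppose that $H(k)\psi_k=\lambda(k)\psi_k$ on a bounded Borel set, with Borel dependence on $k$, bounded $\lambda$, and $|\psi_k(n)|\le Ce^{-|n|^{1/3}}$. For $h\in L_2$ with $\widehat h$ vanishing outside this set, put
\begin{equation}\label{Psi}
\Psi h=\sum_ne^{i\langle n,\vartheta\rangle+i\langle n\omega,x\rangle}h_n,\qquad\widehat h_n(k)=\psi_k(n)\widehat h(k).
\end{equation}
For every $\vartheta$ the series converges in $H^2$, and $\Psi$ is bounded. The eigenvalue equation gives $A\Psi=\Psi\lambda(D)$. Hence $\Psi$ intertwines the resolvents, and
\begin{equation}\label{int}
f(A)\Psi=\Psi f(\lambda(D))\quad\text{for all bounded Borel }f .
\end{equation}

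Apply this to the family of Theorem~\ref{bloch}. By \eqref{b2},
\[
\|(\Psi-I)h\|+\||D|^{-1}(\Psi-I)h\|\le C\||D|h\| .
\]
By \eqref{int},
\[
f(A)h-f(\lambda(D))h=f(A)(I-\Psi)h+(\Psi-I)f(\lambda(D))h .
\]
The norm of this vector is at most $C\sup|f|\,\||D|h\|$. If $|f(E)|\le E^{-1/2}$, it is also at most $C\|h\|$. Here we use $A\ge\alpha|D|^2$, \eqref{b3}, and the boundedness of $\mathcal K$.

Now split $\phi=\phi'+\phi''$, where $\widehat{\phi'}(\xi)=1_{\mathcal K}(\eps\xi)\widehat\phi(\xi)$. A unitary dilation takes $A_\eps$ and $A^0_\eps$ to $\eps^{-2}A$ and $\eps^{-2}\lambda(D)$. So the contribution of $\phi'$ is at most $C\eps\sup|f|\,\|\phi\|_{H^1}$ in \eqref{f}, and at most $C\eps\|\phi\|$ in \eqref{sin}.

For $\phi''$ we separate the regions $|\xi|\le\eps^{-1/2}$ and $|\xi|>\eps^{-1/2}$. By \eqref{b1} with $q=d+4$,
\[
\|\phi''\|^2\le C\eps^2\bigl(\|\phi\|_{L_1}^2+\|\phi\|_{H^2}^2\bigr),\qquad
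\||D|^{-1}\phi''\|^2\le C\eps^2\bigl(\|\phi\|_{L_1}^2+\|\phi\|_{H^1}^2\bigr).
\]
The first bound completes the proof of \eqref{f}, and hence of \eqref{cos}. The second gives \eqref{sin}, since both $A_\eps$ and $A^0_\eps$ are at least $c|D|^2$. \qed

\section{Elimination of resonant frequencies}\label{s3}

In this section $B$ is large and $0<\delta<1$. The parameter $p=(\omega,p')$ runs over $P=\mathcal O\times[-B,B]^m$, where $m\ge0$. The section of a set $Y$ at $p$ is denoted by $Y_p$. It is empty for $p\notin P$.

\begin{lemma}\label{steep}
Let $Y\subset P\times[-B,B]^d$ have complexity at most $B$, and let $\mes Y_p\le\delta$ for all $p$. Then for $1\le K\le K'$
\[
\mes\{p:\ n\omega\in Y_p\text{ for some }K\le|n|\le K'\}\le B^C\bigl(K^{-1}+(K')^N\delta^{1/d}\bigr).
\]
\end{lemma}
\begin{proof}
We use the maximum norm in $\R^d$. Put $\rho=\delta^{1/d}$, and let $J$ be an integer of size $B^{C_1}$, to be chosen below. We may assume $K\ge B^2$ and $J\rho\le1$, since otherwise the bound is trivial. Because $\omega_1,\dots,\omega_d$ is a basis, any relevant $n$ has a coordinate $n_i$ with $i>d$ and $|n_i|\ge2h$, where $h=cK$.

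For $i>d$ and $v\in\{0,\dots,J\}^d$, let $T=T_{i,v}$ be the shift of $\omega_i$ by $\rho v$. Let $U_T$ be the set of $p$ for which some $x\in Y_{Tp}$ has $\dist(x,Y_p)>h\rho$. By (S2), select such a point $x=f(p)$, and put $f=0$ outside $U_T$. If both $p$ and $T^{-1}p$ lie in $U_T$, then $f(T^{-1}p)\in Y_p$, and therefore
\[
|f(p)-f(T^{-1}p)|>h\rho .
\]
The variation bound in (S2) gives $\int|f(p)-f(T^{-1}p)|\,dp\le B^CJ\rho$. So these $p$ have measure at most $B^CJ/h$. By (S1), the points $p\in U_T$ with $T^{-1}p\notin U_T$ have measure at most $B^CJ\rho$. Thus $U=\bigcup_TU_T$ has measure at most $(BJ)^C(K^{-1}+\rho)$ and complexity at most $(BJ)^C$.

Fix $n$ and a corresponding $i$, and let $S_n=\{p\notin U:n\omega\in Y_p\}$. Suppose that $S_n$ contains a cube of side $J\rho$ with lower corner $p$. Then $n\omega+n_i\rho v\in Y_{T_{i,v}p}$ for every $v$. Since $p\notin U$, all these points are within $|n_i|\rho/2$ of $Y_p$. Hence the whole cube $n\omega+n_i\rho[0,J]^d$ is within $|n_i|\rho$ of $Y_p$. Apply (S3) to the part of $Y_p$ in the concentric cube of triple side:
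\[
(J|n_i|\rho)^d\le\rho^d+B^{C_2}|n_i|\rho\,(3J|n_i|\rho)^{d-1}.
\]
Here $C_2$ does not depend on $J$, so this is false when $C_1$ is large. Therefore $S_n$ contains no such cube, and (S3) gives $\mes S_n\le B^C\rho$. It remains to sum over $n$.
\end{proof}

\begin{lemma}\label{multi}
Fix $r\ge1$. Let $Y\subset P\times[-B,B]^{dr}$ have complexity at most $B$, and let $\mes Y_p\le\delta$ for all $p$. Consider the set of $p$ such that $(n^{(1)}\omega,\dots,n^{(r)}\omega)\in Y_p$ for some vectors with $K_i\le|n^{(i)}|\le K_i'$. Its measure is at most
\[
B^C\Bigl(\sum_{i=1}^r\frac{(K_1'\cdots K_{i-1}')^N}{K_i}+(K_1'\cdots K_r')^N\delta^c\Bigr).
\]
\end{lemma}
\begin{proof}
We use induction on $r$. Let $Y'$ consist of the pairs $(p,x_1)$ for which $Y_{p,x_1}$ contains a cube of volume $\delta^{1/2}$. Then $\mes Y'_p\le\delta^{1/2}$ by Fubini's theorem, and Lemma~\ref{steep} applies to $Y'$. For each $n^{(1)}$, the set
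\[
\{(p,x_2,\dots,x_r):\ n^{(1)}\omega\notin Y'_p,\ (n^{(1)}\omega,x_2,\dots,x_r)\in Y_p\}
\]
has complexity at most $B^C$, uniformly in $n^{(1)}$. By (S3), its sections have measure at most $B^C\delta^c$. Apply the induction hypothesis and sum over $n^{(1)}$.
\end{proof}

\begin{lemma}\label{elim}
Let $Y\subset[-B,B]^m\times[-B,B]$ have complexity at most $B$. Suppose that each section $Y^t=\{y:(y,t)\in Y\}$ has measure at most $\delta$. Then $\mes\bigcup_t(Y^t\times Y^t)\le B^C\delta$.
\end{lemma}
\begin{proof}
Each set $T(y)=\{t:y\in Y^t\}$ has at most $B^C$ components. If $T(y)$ meets $T(y')$, the left endpoint $t_0$ of a component of the intersection is a left endpoint for one of the two sets, say for $T(y)$. Then either $y'\in Y^{t_0}$, or $y'\in Y^t$ for all $t>t_0$ close to $t_0$. For fixed $y$ and $t_0$, such $y'$ have measure at most $2\delta$ by Fatou's lemma. Sum over $t_0$ and integrate in $y$.
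\end{proof}

\section{Approximate inverses}\label{s4}

\subsection{Normalization and scales}
Let $\kappa$ be a small negative power of $2$. We consider energies in
\[
I_\kappa=[\alpha\kappa^2/2,\ 8\kappa^2/\alpha]\ \supset\ I'_\kappa=[3\alpha\kappa^2/4,\ 6\kappa^2/\alpha].
\]
For $\theta\in\R^d$, let $w$ be the diagonal matrix with entries $w_n=(|\theta+n\omega|^2+\kappa^2)^{1/2}$, and put
\[
M=M(\theta,E)=w^{-1}(H(\theta)-E)w^{-1}.
\]
This matrix is Hermitian, and $|M_{nm}|\le Ce^{-c_0|n-m|}$ uniformly in all parameters. It extends analytically to $|\operatorname{Im}\theta|\le\kappa/2$ with the same bound.

A site $n$ is \emph{singular} if $|\theta+n\omega|\le C_0\kappa$. We fix $C_0\ge2$ so large that $M_\Lambda\ge\alpha/2$ whenever $\Lambda$ contains no singular site. For such $\Lambda$, conjugation by $e^{c|n-m|}$ with a small $c$ (the Combes--Thomas argument) gives
\begin{equation}\label{CT}
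|(M_\Lambda^{-1})_{nm}|\le Ce^{-c|n-m|}.
\end{equation}

Define the scales
\[
L_1=\kappa^{-1/(16\tau)},\qquad L_{j+1}=L_j^\beta,\qquad\eta_j=\exp(-L_j^{1/\beta})\qquad(j\ge0).
\]
The exponent $\beta\ge6$ depends only on $d$ and $N$ and is fixed in Lemma~\ref{ann}. All scales are positive powers of $1/\kappa$, and all inequalities below are asserted for small $\kappa$. For $\omega\in\mathcal O_\gamma$,
\begin{equation}\label{sep}
|n\omega|\ge\kappa^{1/3},\qquad0<|n|\le2L_1^4 .
\end{equation}
In particular, distinct singular sites are more than $2L_1^4$ apart.

\subsection{Regular points}
Let $L$ be one of the scales. We call $\theta$ \emph{$L$-regular at energy $E$} if some $u$ supported in $\Lambda_L$ satisfies
\begin{equation}\label{reg}
e^{-2\sqrt L}\|u\|^2+L^{2N}\|1_{\Lambda_{2L}}(Mu-\delta_0)\|^2\le1 .
\end{equation}
For given $\theta$, a site $n$ is called regular if $\theta+n\omega$ is regular. We write $u_n$ for the corresponding vector shifted to $n+\Lambda_L$.

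Suppose that $|\theta'-\theta|$ and $|E'-E|$ are at most $e^{-2\sqrt L}$, where $\theta'$ may be complex. Then $r_n=\delta_n-M(\theta',E')u_n$ satisfies
\begin{equation}\label{res}
\sum_m|r_n(m)|\,e^{|m-n|/L}\le\tfrac14 .
\end{equation}
Indeed, for the original parameters the sum over $|m-n|\le2L$ is $O(L^{-N/2})$, and the remaining sum is $O(e^{-cL})$. The change of parameters adds $O(\kappa^{-2}L^Ne^{-\sqrt L})$.

\begin{lemma}\label{dec}
Let $v$ be polynomially bounded, with $M(\theta,E')v=0$. Let $S$ be a finite set of sites that are $L$-regular at an energy $E$ with $|E-E'|\le e^{-2\sqrt L}$. Then
\[
|v(n)|\le\sup_{m\notin S}e^{-|m-n|/L}|v(m)|,\qquad n\in S .
\]
\end{lemma}
\begin{proof}
Let $s$ be the same supremum taken over all $m$. For $m\in S$ we have $v(m)=\langle v,r_m\rangle$. By \eqref{res}, $e^{-|m-n|/L}|v(m)|\le s/4$. So $s$ equals the supremum over $m\notin S$.
\end{proof}

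Let $X_j(\omega,E)$ be the set of $\theta$ that are not $L_j$-regular. If $\Lambda=\Lambda_{L_j/3}$ has no singular site, then $u=M_\Lambda^{-1}\delta_0$ satisfies \eqref{reg} by \eqref{CT}. Hence $X_j\subset[-CL_j,CL_j]^d$.

Substitute $u=w_0wy$ in \eqref{reg}. The left-hand side becomes a strictly convex quadratic function of $y$ whose coefficients are rational in $(\theta,\omega,E)$. Its minimum is a ratio of two determinants. So the condition $\theta\in X_j(\omega,E)$ has complexity at most $L_j^C$, with $C=C(d,N)$. By (S1), the same holds for
\[
W_j=\{\omega\in\mathcal O:\ \text{for every }E\in I_\kappa,\ X_j(\omega,E)\text{ contains no cube of side }\eta_j\}.
\]
By (S3),
\begin{equation}\label{ldt}
\mes X_j(\omega,E)\le L_j^C\eta_j,\qquad\omega\in W_j,\quad E\in I_\kappa .
\end{equation}

\subsection{The first two scales}
For $j=0,1$, let $\lambda_j(k)$ be the lowest eigenvalue of $H(k)$ restricted to $\Lambda_{2L_j/3}$.

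\begin{lemma}\label{init}
Let $\omega\in\mathcal O_\gamma$ and $j\in\{0,1\}$.

{\rm(a)} For $|k|\le C_0\kappa$ we have $\alpha|k|^2\le\lambda_j(k)\le\alpha^{-1}|k|^2$, and the Hessian of $\lambda_j$ is at least $\alpha I$.

{\rm(b)} The point $\theta$ is $L_j$-regular at $E\in I_\kappa$ provided that $|\lambda_j(\theta+n\omega)-E|\ge e^{-L_j^{1/3}}$ for every singular site $n\in\Lambda_{L_j/3}$.

{\rm(c)} We have $\omega\in W_j$.
\end{lemma}
\begin{proof}
(a) Write $H$ for the restriction and put $t_0=\kappa^{1/3}$. The two-sided bound follows from $H(k)\ge\alpha D_k^*D_k$, \eqref{sep}, and the test vector $\delta_0$. By the min-max principle, all other eigenvalues are at least $\alpha t_0^2/4$. For complex $k$ with $|k|\le t_0$,
\[
\|(H(0)+t_0^2)^{-1/2}(H(k)-H(0))(H(0)+t_0^2)^{-1/2}\|\le C|k|/t_0 .
\]
The eigenvalue $0$ of $H(0)$ is simple, with a gap at least $\alpha t_0^2$. So for $|k|\le ct_0$, the disc of radius $\alpha t_0^2/2$ contains exactly one eigenvalue of $H(k)$, which is analytic in $k$. By Cauchy's inequalities, its third derivatives are $O(1/t_0)$ for $|k|\le C_0\kappa$. The Hessian at zero is at least $2\alpha I$, and $\kappa/t_0$ is small. This proves (a).

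(b) Put $L=L_j$. We may assume that there is a singular site $n\in\Lambda_{L/3}$. It is the only one in $\Lambda=n+\Lambda_{2L/3}\subset\Lambda_L$. By the hypothesis and the proof of (a), $u=M_\Lambda^{-1}\delta_0$ has norm at most $CL^2e^{L^{1/3}}$. On $\Lambda'=\Lambda\setminus\{n\}$,
\[
u=M_{\Lambda'}^{-1}1_{\Lambda'}\bigl(\delta_0-u(n)M\delta_n\bigr).
\]
By \eqref{CT}, $u$ decays exponentially away from $0$ and $n$. Both sites are at distance at least $L/3$ from the complement of $\Lambda$. Hence $\|Mu-\delta_0\|\le e^{-cL}$, and \eqref{reg} holds.

(c) By (a), the set $\{|k|\le C_0\kappa:|\lambda_j(k)-E|\le s\}$ meets each line in a set of length at most $C\sqrt s$. So (b) gives $\mes X_j\le CL_j^Ne^{-L_j^{1/3}/2}<\eta_j^d$.
\end{proof}

\subsection{Regular annuli}
Let $j\ge1$. Write $\ell=L_{j-1}$, $L=L_j$ and $r=2^{d+1}$. Define
\[
\rho_0=L^2,\qquad R_i=\rho_i^{10N},\qquad\rho_{i+1}=R_i^{3N},\qquad
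\mathcal A_i=\{n:\rho_i<|n|\le R_i\}\quad(0\le i\le r).
\]
We say that $\omega$ has property $(\mathrm P_j)$ if, for every $\theta\in\R^d$ and $E\in I_\kappa$, one of the annuli $\mathcal A_0,\dots,\mathcal A_r$ consists of $\ell$-regular sites.

\begin{lemma}\label{ann}
One can choose $\beta=\beta(d,N)$ so that $2R_r\le L_{j+1}$ and the set of $\omega\in W_{j-1}$ without property $(\mathrm P_j)$ has measure at most $L_j^{-1}$.
\end{lemma}
\begin{proof}
For $\omega\in W_{j-1}$, let $Y_\omega$ be the set of $(x_1,\dots,x_r)$ such that
\[
\theta'+x_i\in X_{j-1}(\omega,E),\qquad i=1,\dots,r,
\]
for some $E\in I_\kappa$ and $\theta'\in[-C\ell,C\ell]^d$. For fixed $(\theta',E)$, the admissible values of one $x_i$ have measure at most $\ell^C\eta_{j-1}$ by \eqref{ldt}. Eliminate the $d+1$ real parameters $(\theta',E)$ one at a time by Lemma~\ref{elim}. Each step doubles the number of the $x_i$. We obtain $\mes Y_\omega\le\ell^C\eta_{j-1}$. The set $Y$ has complexity at most $\ell^C$.

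If $(\mathrm P_j)$ fails, choose a non-regular site $n^{(i)}$ in each $\mathcal A_i$, and take $\theta'=\theta+n^{(0)}\omega$. Then the vectors $x_i=(n^{(i)}-n^{(0)})\omega$ form a point of $Y_\omega$, and $\rho_i/2\le|n^{(i)}-n^{(0)}|\le2R_i$. By Lemma~\ref{multi}, such $\omega$ have measure at most
\[
\ell^C\bigl(L^{-2}+R_r^{2N}\eta_{j-1}^c\bigr),
\]
where $C$ depends only on $d$ and $N$. Choose $\beta>C+1$, large enough also for $2R_r\le L^\beta$. The second term is smaller than any fixed negative power of $\ell$ when $\kappa$ is small. The claim follows.
\end{proof}

\subsection{The induction step}
\begin{lemma}\label{step}
If $\omega\in W_j$ has property $(\mathrm P_j)$, then $\omega\in W_{j+1}$.
\end{lemma}
\begin{proof}
Fix $E\in I_\kappa$, and cover $[-CL_{j+1},CL_{j+1}]^d$ by a grid of cubes of side $\eta=e^{-3\sqrt\ell}$. Consider one cube, with centre $\theta_0$. Choose an annulus $\mathcal A=\{\rho<|n|\le R\}$ from the list whose sites are $\ell$-regular at $\theta_0$. Let $u_n$, $n\in\mathcal A$, be the corresponding vectors. They satisfy \eqref{res} for all complex $\theta$ within $e^{-2\sqrt\ell}$ of $\theta_0$.

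Put $\mathcal I=\Lambda_\rho$ and $m=\#\mathcal I\le CR^{1/10}$. Since $\eta_j=e^{-\ell}$, \eqref{ldt} gives $m\,\mes X_j<\eta^d$. So the cube contains a point $\theta_1$ at which all sites of $\mathcal I$ are $L$-regular. Let $u_n$, $n\in\mathcal I$, be the corresponding vectors. From now on all the $u_n$ are fixed.

Define
\[
\mathcal R(\theta)f=\sum_{n\in\mathcal A}f(n)\bigl(\delta_n-M(\theta)u_n\bigr).
\]
By \eqref{res}, its norm is at most $1/4$ in $\ell_1$, and also in $\ell_1$ with the weight $\exp(\dist(n,\Lambda_{2\rho})/\ell)$. For $n\in\mathcal I$ set
\[
f_n=(I-\mathcal R)^{-1}Mu_n,\qquad y_n=u_n-\sum_{n'\in\mathcal A}f_n(n')u_{n'} .
\]
Then
\begin{equation}\label{My}
My_n=f_n-1_{\mathcal A}f_n=1_{\mathcal I}f_n+1_{\{|\cdot|>R\}}f_n .
\end{equation}
The vector $u_n$ is supported in $\Lambda_{2\rho}$, so the weighted norm of $f_n$ is at most $e^{2\sqrt L}$. Consequently
\[
\|y_n\|\le e^{3\sqrt L},\qquad\|1_{\{|\cdot|>R\}}f_n\|_1\le e^{2\sqrt L-(R-2\rho)/\ell}.
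\]

The $(m\times m)$-matrix $S(\theta)=(f_n(n'))_{n',n\in\mathcal I}$ is analytic in $\theta$, and $|\det S|\le e^{2m\sqrt L}$. At $\theta_1$ we have $\|Mu_n-\delta_n\|_1\le1/4$ for $n\in\mathcal I$. Also $\mathcal R\delta_n=0$ for these $n$. Thus $\|S(\theta_1)-I\|_{\ell_1\to\ell_1}\le1/3$, and $|\det S(\theta_1)|\ge(2/3)^m$.

Apply Lemma~\ref{cartan} to $\det S$, with $b=3m\sqrt L$ and $h=L^2$. Outside a subset of the cube of relative measure $Ce^{-L^2}$, Cramer's rule gives
\[
\|S(\theta)^{-1}\|\le e^{CmL^{5/2}}\le e^{R^{1/4}},
\]
because $R\ge L^{40}$. For such $\theta$ put $u=\sum_{n\in\mathcal I}(S^{-1}\delta_0)(n)\,y_n$. This vector is supported in $\Lambda_{2R}\subset\Lambda_{L_{j+1}}$. It satisfies $\|u\|\le e^{R^{1/3}}$, and $\|Mu-\delta_0\|\le e^{-\sqrt R}$ by \eqref{My}. Hence $\theta$ is $L_{j+1}$-regular.

Summing over the cubes, we get $\mes X_{j+1}\le CL_{j+1}^de^{-L^2}<e^{-dL}=\eta_{j+1}^d$.
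\end{proof}

Call $\omega\in\mathcal O_\gamma$ \emph{$\kappa$-good} if it belongs to every $W_j$ and has every property $(\mathrm P_j)$. By Lemmas~\ref{init}--\ref{step}, the other points of $\mathcal O_\gamma$ have measure at most $2/L_1$. This bound is summable over dyadic $\kappa$. The Borel--Cantelli lemma gives the following result.

\begin{proposition}\label{good}
Almost every $\omega\in\mathcal O_\gamma$ is $\kappa$-good for all dyadic $\kappa\le\kappa_0(\omega)$.
\end{proposition}

\section{Construction of Bloch waves}\label{s5}

\subsection{Double resonances}
Fix a large number $a\ge5$. A pair $(k,\omega)$ with $|k|\le L_j$ and $\omega\in W_j$ is \emph{resonant at level $j$} if
\[
k+n\omega\in X_j(\omega,E')\quad\text{for some }L_j^a\le|n|\le4L_{j+1}^a
\]
and some eigenvalue $E'\in I_\kappa$ of $H(k)_{\Lambda_{L_{j+1}}}$.

Let $Y_{(k,\omega)}$ be the union of the sets $X_j(\omega,E')-k$ over these eigenvalues. The set $Y$ has complexity at most $L_{j+1}^C$. By \eqref{ldt}, its sections have measure at most $L_{j+1}^C\eta_j$. Lemma~\ref{steep} therefore gives, for $a\ge a_0(d,N)$ and small $\kappa$,
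\begin{equation}\label{dr}
\mes\{(k,\omega)\text{ resonant at level }j\}\le L_{j+1}^C\bigl(L_j^{-a}+L_{j+1}^{aN}\eta_j^{1/d}\bigr)\le L_j^{-a/2}.
\end{equation}

\subsection{Decay of generalized eigenvectors}
\begin{lemma}\label{loc}
Let $\omega$ be $\kappa$-good, $j\ge1$ and $|k|\le L_j$. Suppose that $(k,\omega)$ is not resonant at level $j$. Let $H(k)\psi=E\psi$ with $E\in I'_\kappa$, $\psi(0)=1$ and $|\psi(n)|\le L_j(1+|n|)^N$. Then $v=w\psi/w_0$ satisfies
\[
|v(n)|\le e^{-\sqrt{|n|}},\qquad2L_j^a\le|n|\le2L_{j+1}^a .
\]
\end{lemma}
\begin{proof}
We have $Mv=0$ and $|v(n)|\le L_j^C(1+|n|)^{N+1}$. Take an annulus $\{\rho<|n|\le R\}$ given by $(\mathrm P_j)$. By Lemma~\ref{dec},
\[
|v(n)|\le R^Ce^{-R/(5L_{j-1})},\qquad R/4\le|n|\le3R/4 .
\]
Together with the decay of the entries of $M$, this shows that $\widetilde\psi=1_{\Lambda_{R/2}}\psi$ satisfies $\|(H(k)-E)\widetilde\psi\|\le e^{-L_j}$. Since $\|\widetilde\psi\|\ge1$, the matrix $H(k)_{\Lambda_{L_{j+1}}}$ has an eigenvalue $E'\in I_\kappa$ with $|E-E'|\le e^{-L_j}$.

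By non-resonance, all sites with $L_j^a\le|n|\le4L_{j+1}^a$ are $L_j$-regular at energy $E'$. Apply Lemma~\ref{dec} again. For $n$ in the stated range it gives $|v(n)|\le|n|^Ce^{-|n|/(2L_j)}$. This suffices, since $L_j\le|n|^{1/3}$.
\end{proof}

\begin{corollary}\label{pp}
For almost every $\omega$ there is $E_0>0$ such that, for almost every $k$, the measure $\mu_k$ is purely atomic on $[0,E_0]$ and has no atom at $0$. At each atom in $(0,E_0]$ we have $\psi^E(n)=O(e^{-\sqrt{|n|}})$.
\end{corollary}
\begin{proof}
Take $E_0=\kappa_0^2$ with $\kappa_0$ dyadic and small. The intervals $I'_\kappa$, $\kappa\le\kappa_0$, cover $(0,E_0]$. By \eqref{dr}, for each $\kappa$ almost every pair $(k,\omega)$ is resonant at only finitely many levels. So Lemma~\ref{loc} applies to the solutions of Lemma~\ref{gen} for all large $j$. Thus $\psi^E$ decays as stated for $\mu_k$-almost every $E\in(0,E_0]$. It is then an eigenvector with $\psi^E(0)=1$, so $E$ is an atom. Finally, $H(k)$ is injective unless $k\in\Z^N\omega$.
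\end{proof}

\subsection{Proof of Theorem~\ref{bloch}}\label{pb}
Let $\omega$ be $\kappa$-good. From the shell $\kappa\le|k|<2\kappa$ we remove the points $k$ of three kinds:
\begin{enumerate}
\item[(i)] $(k,\omega)$ is resonant at some level $j\ge2$;
\item[(ii)] $|k+n\omega|\le C_0\kappa$ and $|\lambda_1(k+n\omega)-\lambda_1(k)|<2e^{-L_1^{1/3}}$ for some $0<|n|\le5L_2^a$;
\item[(iii)] $|k+n\omega|<e^{-|n|^{1/4}}$ for some $|n|>L_1^4$.
\end{enumerate}
Choose $a$ so large that $2L_2^{-a/2}\le\kappa^{d+q+1}$. By \eqref{dr} and summation over $\kappa$, for almost every $\omega$ the set (i) has measure at most $C(\omega)\kappa^{d+q}$ in every shell.

For (ii) we use Lemma~\ref{init}(a). The derivative of $\lambda_1(k+n\omega)-\lambda_1(k)$ in the direction of $n\omega$ is at least $\alpha|n\omega|\ge\alpha\gamma|n|^{-\tau}$. So this set has measure at most $L_2^{Ca}e^{-L_1^{1/3}}$. The set (iii) also has measure smaller than any power of $\kappa$. Let $\mathcal K$ be the union of what remains of the shells, for all sufficiently small $\kappa$. Then \eqref{b1} holds.

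Fix $k\in\mathcal K$ in the shell with index $\kappa$. By \eqref{sep}, the only singular site in $\Lambda_{L_1^4}$ is $0$. Moreover,
\begin{equation}\label{ratio}
w_0/w_n\le C\kappa|n|^{4\tau},\qquad n\ne0 .
\end{equation}
For $|n|\le L_1^4$ this follows from $w_n\ge|n\omega|/2$. For larger $|n|$ it follows from $w_0/w_n\le3$ and $L_1^{16\tau}=\kappa^{-1}$.

Let $\varphi$ be the eigenvector for $\lambda_1(k)$ on $\Lambda=\Lambda_{2L_1/3}$. Since $M_{\Lambda\setminus\{0\}}$ is invertible, we may normalize it by $\varphi(0)=1$. By \eqref{CT}, $|w_n\varphi(n)/w_0|\le Ce^{-c|n|}$. Hence
\[
\|\varphi-\delta_0\|\le C\kappa,\qquad\|(H(k)-\lambda_1(k))\varphi\|\le Ce^{-cL_1}.
\]
It follows that $\mu_k$ gives mass at least $3/4$ to the interval $|E-\lambda_1(k)|\le e^{-\sqrt{L_1}}$, which lies in $I'_\kappa$. By Lemma~\ref{gen}, this interval contains a generalized eigenvalue $E$ with $K(E)\le C$. Put $v=w\psi^E/w_0$. We estimate $v$ in three regions.

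By Lemma~\ref{loc}, $|v(n)|\le e^{-\sqrt{|n|}}$ for $|n|\ge2L_2^a$.

Since (ii) is excluded, Lemma~\ref{init}(b) shows that all sites with $L_1<|n|\le4L_2^a$ are $L_1$-regular at $E$. So Lemma~\ref{dec} gives the same bound for $L_1^4<|n|\le2L_2^a$.

On $\Lambda'=\Lambda_{L_1^4}\setminus\{0\}$ we have
\[
v=-M_{\Lambda'}^{-1}1_{\Lambda'}M\bigl(\delta_0+1_{\{|\cdot|>L_1^4\}}v\bigr).
\]
By \eqref{CT}, $|v(n)|\le Ce^{-\sqrt{|n|}}$ there as well.

Combining these bounds with \eqref{ratio}, \eqref{dio} and the exclusion of (iii), we obtain \eqref{b2} for $\psi_k=\psi^E$. In particular, $\lambda(k)=E$ is an atom of $\mu_k$ of mass greater than $1/2$. There is only one such atom, so $\lambda$ and $\psi_k$ are Borel functions of $k$.

The two-sided bound in \eqref{b3} follows from Lemma~\ref{init}(a). By \eqref{b2}, $D_k\psi_k=k\delta_0+D_0\psi_k+O(|k|^2)$. So \eqref{g0} gives $\lambda(k)\ge\langle g^0k,k\rangle-O(|k|^3)$. For the opposite inequality, fix finitely supported almost minimizers $\chi_i$ in \eqref{g0} for the coordinate vectors, with $\chi_i(0)=0$. Testing $\lambda_1(k)$ with $\delta_0+\sum k_i\chi_i$ gives $\lambda(k)\le\langle g^0k,k\rangle+o(|k|^2)$. \qed

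\section{Absolute continuity and ballistic transport}\label{s6}

\subsection{The group velocity}
Localization for $H(k)$ does not by itself exclude singular spectrum of $A$. We must also show that the eigenvalues really move with $k$.

\begin{lemma}\label{vel}
Let $\omega$ be $\kappa$-good. For almost every $k$ the following holds. If $H(k)\psi=E\psi$ with $E\in I'_\kappa$, $\|\psi\|=1$ and $\psi(n)=O(e^{-|n|^{1/3}})$, then
\[
V:=\langle\nabla_kH(k)\psi,\psi\rangle\ne0 .
\]
\end{lemma}
\begin{proof}
Fix $j$, and put $\Lambda=\Lambda_{L_{j+1}}$, $B=L_{j+1}$ and $\sigma=e^{-L_j}$. For $|k|\le L_j$, let $\lambda^i(k)$ be the ordered eigenvalues of $H(k)_\Lambda$. Let
\[
P^i(k)=\lim_{s\to0}\,(-\mathrm is)(H(k)_\Lambda-\lambda^i(k)-\mathrm is)^{-1}
\]
be the corresponding eigenprojections. By Descartes' rule for the characteristic polynomial and (S1), the functions $\lambda^i$ and the entries of $P^i$ have complexity at most $B^C$.

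By (S2), $\int\|\nabla P^i\|\,dk\le B^C$. Likewise, the integral of $|\nabla(\lambda^i-\lambda^{i'})|$ over the set $\{|\lambda^i-\lambda^{i'}|\le2\sigma^{1/2}\}$ is at most $B^C\sigma^{1/2}$. Hence, outside a set of measure $B^C\sigma^{1/4}$, all these functions are differentiable and
\begin{equation}\label{sm}
\|\nabla P^i\|\le\sigma^{-1/4},\qquad
|\lambda^i-\lambda^{i'}|\le2\sigma^{1/2}\ \Longrightarrow\ |\nabla\lambda^i-\nabla\lambda^{i'}|\le\sigma^{1/4}.
\end{equation}

Let $Y_i$ be the set of $k$, $|k|\le L_j$, with the following two properties:
\begin{itemize}
\item $\lambda^i(k)\in I_\kappa$, and $\lambda^i$ is differentiable at $k$ with $|\nabla\lambda^i(k)|\le\sigma^{1/5}$;
\item for some $n_0\in\Lambda_{L_j}$, we have $k+n_0\omega\in X_j(\omega,E')$ for all $E'\in I_\kappa$ with $|E'-\lambda^i(k)|\le\sigma^{1/5}$.
\end{itemize}
This set has complexity at most $B^C$. Suppose that it contains a cube of side $\eta_j^{1/(2d)}$. On this cube $\lambda^i$ differs by at most $\sigma^{1/5}$ from its value $E'$ at the centre. So the cube is covered by the sets $X_j(\omega,E')-n_0\omega$, $n_0\in\Lambda_{L_j}$. This contradicts \eqref{ldt}. By (S3), $\mes Y_i\le B^C\eta_j^{1/(2d)}$.

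These measure bounds are summable in $j$. So almost every $k$ satisfies \eqref{sm} and lies in no $Y_i$, for all large $j$. Take such a $k$ and an eigenvector $\psi$ as in the statement.

For large $j$, the vector $\widetilde\psi=1_\Lambda\psi$ satisfies $\|(H_\Lambda-E)\widetilde\psi\|\le\sigma$. Choose one index $i$ for each distinct eigenvalue with $|\lambda^i-E|\le\sigma^{1/2}$. Then $\|\widetilde\psi-\sum P^i\widetilde\psi\|\le\sigma^{1/2}$. Differentiating $(H_\Lambda-\lambda^i)P^i=0$ gives
\[
\langle(\nabla H_\Lambda-\nabla\lambda^i)P^i\widetilde\psi,\widetilde\psi\rangle
=-\langle(\nabla P^i)\widetilde\psi,(H_\Lambda-\lambda^i)\widetilde\psi\rangle=O(\sigma^{1/4}).
\]
Sum over the chosen indices and use \eqref{sm}. For any one of them we obtain
\[
V=\nabla\lambda^i(k)+O(B^C\sigma^{1/4}).
\]

Suppose that $V=0$. Then $|\nabla\lambda^i(k)|\le\sigma^{1/5}$. Let $n_0$ be a site where $|w_n\psi(n)|$ is maximal; it lies in $\Lambda_{L_j}$ for large $j$. By Lemma~\ref{dec} with $S=\{n_0\}$, this site is not $L_j$-regular at any energy within $e^{-2\sqrt{L_j}}$ of $E$. Hence $k\in Y_i$, a contradiction.
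\end{proof}

\subsection{Proof of Theorem~\ref{ac}}
Fix $\omega$ and $E_0$ as in Corollary~\ref{pp}. For each $\vartheta$, let $\mathfrak H_\vartheta$ be the set of vectors that have absolutely continuous spectral measure for $A$ and satisfy \eqref{ball}. It is a closed subspace of $L_2(\R^d)$.

Enumerate the atoms of $\mu_k$ in $(0,E_0]$ measurably, by decreasing mass and then by position. By Lusin's theorem, the domain of each branch is, up to a null set, a countable disjoint union of compact sets, which we call \emph{patches}, with the following properties. On a patch, the atom $\lambda(k)$ and the eigenvector $\psi_k=\psi^{\lambda(k)}$ are continuous. The bound $|\psi_k(n)|\le Ce^{-|n|^{1/3}}$ holds uniformly, and $|\langle\psi_k,\psi_{k'}\rangle|\ge1/2$. (In this subsection $\lambda$ and $\psi_k$ refer to an arbitrary branch.)

On a patch,
\[
(\lambda(k')-\lambda(k))\langle\psi_{k'},\psi_k\rangle=\langle(H(k')-H(k))\psi_{k'},\psi_k\rangle .
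\]
So $\lambda$ is Lipschitz there, and
\[
\lambda(k')-\lambda(k)=\langle V(k),k'-k\rangle+o(|k'-k|),
\]
where $V(k)$ is the vector of Lemma~\ref{vel} for $\psi_k/\|\psi_k\|$. Extend $\sqrt\lambda$ to a Lipschitz function $\nu$ on $\R^d$. At density points of the patch where $\nu$ is differentiable, $\nabla\nu=V/(2\sqrt\lambda)$. By Lemma~\ref{vel}, $\nabla\nu\ne0$ almost everywhere on the patch.

Let $\widehat h\in L_2$ vanish outside the patch, and define $\Psi h$ by \eqref{Psi}. We claim that $\Psi h\in\mathfrak H_\vartheta$ for every $\vartheta$.

Let $I\subset\R$ be a Borel null set. By the coarea formula, $\lambda^{-1}(I)$ meets the patch in a null set. So \eqref{int} gives $1_I(A)\Psi h=\Psi1_I(\lambda(D))h=0$. This proves absolute continuity.

Next, by \eqref{int},
\[
e^{-itA^{1/2}}\Psi h=\sum_ne^{i\langle n,\vartheta\rangle+i\langle n\omega,x\rangle}e^{-it\nu(D)}h_n ,
\]
and the series converges in $L_2$ uniformly in $t$. For $y\in\R^d$, as $|t|\to\infty$,
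\[
\int e^{i\langle y,x\rangle/t}|e^{-it\nu(D)}h_n|^2dx
=\int e^{it(\nu(k)-\nu(k-y/t))}\,\widehat h_n(k-y/t)\,\overline{\widehat h_n(k)}\,dk
\ \longrightarrow\ \int e^{i\langle y,\nabla\nu\rangle}|\widehat h_n|^2dk .
\]
Thus the distribution of $x/t$ for each term converges weakly to the distribution of $\nabla\nu$ under $|\widehat h_n|^2dk$. The latter has no atom at zero. So each term satisfies \eqref{ball}, and the claim follows.

It remains to prove completeness. For $\phi\in L_2(\R^d)$,
\[
1_{[0,E_0]}(A)\phi=\mathcal U\bigl(\widehat\phi(k)\,1_{[0,E_0]}(H(k))\delta_0\bigr)\quad\text{in }L_2(\T^N\times\R^d).
\]
By Corollary~\ref{pp} and Lemma~\ref{gen}, the right-hand side is the sum, over all patches, of the vectors $\Psi h$ with $\widehat h(k)=\mu_k(\{\lambda(k)\})\widehat\phi(k)$ on the patch. The sum converges in $L_2(\T^N\times\R^d)$. A subsequence of partial sums therefore converges in $L_2(\R^d)$ for almost every $\vartheta$. Hence $1_{[0,E_0]}(A)\phi\in\mathfrak H_\vartheta$ for almost every $\vartheta$. Letting $\phi$ run through a countable dense set completes the proof. \qed

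\section{Homogenization of solutions}\label{s7}

\subsection{The Cauchy problem}
Let $u_\eps$ and $u_\eps^0$ solve
\[
\partial_t^2u_\eps=-A_\eps u_\eps+F,\qquad\partial_t^2u^0_\eps=-A^0_\eps u^0_\eps+F,
\]
with the same Cauchy data $(\phi_0,\phi_1)$. Theorem~\ref{main} and Duhamel's formula give the following result.

\begin{corollary}
For almost every $\omega$, every $\vartheta$, and $0<\eps\le1$,
\[
\sup_{t\in\R}\|u_\eps(t)-u^0_\eps(t)\|\le C\eps\Bigl(\|\phi_0\|_{H^2\cap L_1}+\|\phi_1\|_{H^1\cap L_1}+\int_\R\|F(s)\|_{H^1\cap L_1}\,ds\Bigr).
\]
\end{corollary}
For the Schr\"odinger-type equation, \eqref{f} gives
\[
\sup_{t\in\R}\|e^{-itA_\eps}-e^{-itA_\eps^0}\|_{H^2\cap L_1\to L_2}\le C\eps .
\]
By density, $\sup_t\|(e^{-itA_\eps^{1/2}}-e^{-it(A^0_\eps)^{1/2}})\phi\|\to0$ for every $\phi\in L_2$.

\subsection{Discussion of the results}
The order $\eps$ and the Sobolev exponents in \eqref{cos} and \eqref{sin} are those of the periodic estimates in \cite{M}. The growth in time has been removed at two costs. The effective operator is dispersive. The data are also taken in $L_1$, which is used only to keep $\widehat\phi$ from concentrating outside $\eps^{-1}\mathcal K$.

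The exceptional set of frequencies depends on $G$, and we have no arithmetic description of it. Theorem~\ref{main} holds for every phase, whereas Theorem~\ref{ac} is proved for almost every phase. Matrix systems and non-analytic coefficients are not covered.

\begin{thebibliography}{99}\small
\bibitem{BPR} S. Basu, R. Pollack, M.-F. Roy, \emph{Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.
\bibitem{BG} A. Benoit, A. Gloria, Long-time homogenization and asymptotic ballistic transport of classical waves, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019), 703--759.
\bibitem{BSu} M. Sh. Birman, T. A. Suslina, Second order periodic differential operators. Threshold properties and homogenization, Algebra i Analiz 15 (2003), no.~5.
\bibitem{BSu08} M. Sh. Birman, T. A. Suslina, Operator error estimates in the homogenization problem for nonstationary periodic equations, Algebra i Analiz 20 (2008), no.~6.
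\bibitem{Bo1} J. Bourgain, \emph{Green's Function Estimates for Lattice Schr\"odinger Operators and Applications}, Ann. of Math. Stud. 158, Princeton, 2005.
\bibitem{Bo2} J. Bourgain, Anderson localization for quasi-periodic lattice Schr\"odinger operators on $\Z^d$, $d$ arbitrary, Geom. Funct. Anal. 17 (2007).
\bibitem{BoG} J. Bourgain, M. Goldstein, On nonperturbative localization with quasi-periodic potential, Ann. of Math. 152 (2000).
\bibitem{BGS} J. Bourgain, M. Goldstein, W. Schlag, Anderson localization for Schr\"odinger operators on $\Z^2$ with quasi-periodic potential, Acta Math. 188 (2002).
\bibitem{DiSi} E. I. Dinaburg, Ya. G. Sinai, The one-dimensional Schr\"odinger equation with a quasiperiodic potential, Funct. Anal. Appl. 9 (1975).
\bibitem{DSu} M. A. Dorodnyi, T. A. Suslina, Spectral approach to homogenization of hyperbolic equations with periodic coefficients, J. Differential Equations 264 (2018).
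\bibitem{DG} M. Duerinckx, A. Gloria, Large-scale dispersive estimates for acoustic operators: homogenization meets localization, arXiv:2304.14046.
\bibitem{DGR} M. Duerinckx, A. Gloria, M. Ruf, A spectral ansatz for the long-time homogenization of the wave equation, arXiv:2303.07684.
\bibitem{DGS} M. Duerinckx, A. Gloria, C. Shirley, Approximate normal forms via Floquet--Bloch theory: Nehoro\v sev stability for linear waves in quasiperiodic media, Comm. Math. Phys. 383 (2021).
\bibitem{El} L. H. Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, Comm. Math. Phys. 146 (1992).
\bibitem{GJLS} A. Y. Gordon, S. Jitomirskaya, Y. Last, B. Simon, Duality and singular continuous spectrum in the almost Mathieu equation, Acta Math. 178 (1997).
\bibitem{JLS} S. Jitomirskaya, W. Liu, Y. Shi, Anderson localization for multi-frequency quasi-periodic operators on $\Z^d$, Geom. Funct. Anal. 30 (2020).
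\bibitem{KPS} Yu. Karpeshina, L. Parnovski, R. Shterenberg, Bethe--Sommerfeld conjecture and absolutely continuous spectrum of multi-dimensional quasi-periodic Schr\"odinger operators, preprint (2020).
\bibitem{KS} Yu. Karpeshina, R. Shterenberg, Extended states for the Schr\"odinger operator with quasi-periodic potential in dimension two, Mem. Amer. Math. Soc. 258 (2019).
\bibitem{Ko} S. M. Kozlov, Averaging differential operators with almost periodic, rapidly oscillating coefficients, Mat. Sb. 107 (1978).
\bibitem{Le} B. Ya. Levin, \emph{Lectures on Entire Functions}, Amer. Math. Soc., 1996.
\bibitem{M} Yu. Meshkova, Variations on the theme of the Trotter--Kato theorem for homogenization of periodic hyperbolic systems, arXiv preprint (2019).
\bibitem{Sh} Y. Shi, Absence of eigenvalues of analytic quasi-periodic Schr\"odinger operators on $\R^d$, Comm. Math. Phys. 386 (2021).
\end{thebibliography}
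\end{document}
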